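\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title{Resolution into Leftons for the $b$-family of Peakon Equations at $b=-2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Simulations of the $b$-family with $b<-1$ show initial data separating into stationary solitary waves, called leftons. We prove that this is the long-time behavior of the non-integrable member $b=-2$, for every positive momentum density of finite energy. No smallness, symmetry or spectral assumption is made. The solution converges, as $t\to\pm\infty$ and not only along a sequence of times, to a finite or countable sum of separating leftons which carry all of the momentum. We also show that every collision is inelastic: a solution that consists of finitely many leftons and no radiation in both time directions is a single lefton. Both results follow from a monotonicity formula in Lagrangian coordinates, valid for arbitrarily large solutions, whose production term detects any departure from a lefton.
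\end{abstract}

\section{Introduction}

The $b$-family of peakon equations can be written as
\begin{equation}\label{bfam}
m_t+um_x+bu_xm=0,\qquad m=u-u_{xx}.
\end{equation}
It contains the Camassa--Holm equation ($b=2$) \cite{ch} and the Degasperis--Procesi equation ($b=3$) \cite{dp,dhh}, and these are its only members that pass the standard tests of integrability \cite{dp,hw,mn}. For every $b$ it has the peakon solutions $ce^{-|x-ct|}$. For $b<-1$ it also has smooth stationary solutions, the leftons \cite{dhh2},
\begin{equation}\label{lefton}
u=a\,\big(\cosh\gamma(x-x_0)\big)^{-1/\gamma},\qquad \gamma=-\frac{b+1}{2}.
\end{equation}

The computations of Holm and Staley \cite{hs1,hs2} divide the family into three regimes.
\begin{itemize}
\item {\bf Peakons} ($b>1$): a train of peakons emerges from the data.
\item {\bf Ramps and cliffs} ($-1<b<1$): the solution spreads out like a Burgers wave.
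\item {\bf Leftons} ($b<-1$): the data drift to the left and settle into several leftons.
\end{itemize}
Charalampidis, Parker, Kevrekidis and Lafortune \cite{cpkl} reproduced this picture, computed the spectrum of the lefton numerically, and found unstable point spectrum for peakons when $b<1$ (see also \cite{lp}). Both \cite{hl} and \cite{cpkl} regard the first and third regimes as instances of the soliton resolution conjecture.

In the peakon regime, resolution for $b=2$ follows from inverse spectral theory \cite{et}. For all $b>1$ and momentum of one sign, a Liouville theorem \cite{mol} and orbital stability \cite{cq} are known. In the lefton regime, Hone and Lafortune \cite{hl} proved the orbital stability of one lefton, and Wu, Liu and Wang \cite{wlw} its asymptotic stability. These two theorems concern small perturbations in an exponentially weighted space, so they do not describe how a large hump breaks up. More generally, large-data soliton resolution is mostly known for integrable equations (a recent example is \cite{ggm}) and for energy-critical wave equations with symmetry \cite{dkm,jl}.

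In this article we prove large-data resolution for $b=-2$, one of the values simulated in \cite{hs2,cpkl}. We use the Lagrangian (reciprocal) coordinate and the conserved quantities of \cite{dhh,dhh2}. The idea of comparing the motion of two conserved densities comes from Tao's monotonicity formula for the defocusing generalized KdV equation \cite{tao}. Here solitary waves exist, so the formula must be an equality on each of them and on any widely spaced collection of them. Our main contribution is a formula with this property. The passage to limit solutions follows the general strategy of Martel and Merle \cite{mm}, but no linearization is used.

The results are stated in Section 2. Section 3 contains the Lagrangian formulation, and Section 4 the monotonicity formula. The theorems are proven in Section 5, and open problems are listed in Section 6. The pointwise inequality behind the monotonicity formula is verified in the Appendix.

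\section{Main Results}

From now on $b=-2$. We parametrize the leftons \eqref{lefton} by $c>0$:
\[
U_c(x)=\tfrac32c^2\sech^2(x/2),\qquad Q_c=U_c-U_c''=\tfrac94c^2\sech^4(x/2).
\]
The conserved momentum and energy are
\[
M=\int m\,dx,\qquad E=\frac12\int(w^2+4w_x^2)\,dx,\qquad w=m^{1/4}.
\]
Here $2E$ is the Casimir $C_2$ of \cite{dhh2,hl}. For $Q_c$ one has $M=6c^2$ and $E=4c$.

We call $m_0\ge0$ \emph{admissible} if $m_0^{1/4}\in H^1(\R)$ and $\{m_0>0\}$ is a nonempty interval, possibly all of $\R$. This includes all positive data of finite energy, in particular those of \cite{hl,wlw}, as well as compactly supported humps. In Section 3 we construct the global solution with such data. It is the classical solution when $m_0$ is smooth.

\begin{theorem}\label{main}
Let $b=-2$ and let $m_0$ be admissible. There are $N^+\in\{1,2,\dots\}\cup\{\infty\}$, numbers $c_1^+\ge c_2^+\ge\dots>0$ and functions $x_j(t)$, $j\le N^+$, such that
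\begin{equation}\label{res}
\lim_{t\to+\infty}\Big\|m(\cdot,t)-\sum_jQ_{c_j^+}(\cdot-x_j(t))\Big\|_{L^1\cap L^\infty}=0 .
\end{equation}
For each $j$, $x_{j+1}(t)-x_j(t)\to+\infty$ and $x_j(t)=O(t^{3/4})$. Moreover,
\begin{equation}\label{sums}
6\sum_j(c_j^+)^2=M,\qquad R^+:=E-4\sum_jc_j^+\ge0 .
\end{equation}
\end{theorem}

Thus the leftons are asymptotically at rest, in the sense that $x_j(t)/t\to0$, and they are ordered with the tallest on the left. By \eqref{res}, $u-\sum_jU_{c_j^+}(\cdot-x_j(t))\to0$ in $W^{2,1}\cap W^{2,\infty}$. The number $R^+$ is the radiated energy; the radiation carries no momentum. From \eqref{sums}, the tallest lefton satisfies $c_1^+\ge2M/(3E)$.

Eq.~\eqref{bfam} is invariant under $(x,t)\mapsto(-x,-t)$. Hence Theorem \ref{main} also provides data $N^-$, $c_j^-$ and $R^-$ for $t\to-\infty$.

\begin{theorem}\label{inel}
Let $b=-2$ and let $m_0$ be admissible. If $N^+$ and $N^-$ are finite and $R^+=R^-=0$, then $m_0$ is a single lefton.
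\end{theorem}

In other words, there are no pure multi-lefton solutions, whatever the number and sizes of the leftons. For inelasticity results for the quartic KdV equation, see \cite{mm2}.

\begin{remark}
The hypothesis is on the momentum. Gaussian momenta are admissible. The Gaussian \emph{velocities} used in \cite{hs2,cpkl} have momenta that are negative in the far tails, and are not covered.
\end{remark}

\section{Lagrangian formulation}

\subsection{The flow and its conservation laws}

Put $v=\sqrt m$ and label the particles by $y$, where $dy=dx/v$ at $t=0$. Since $m_0^{1/4}\in H^1$, the function $v$ is bounded and vanishes at least linearly at any finite endpoint of $\{m_0>0\}$. Therefore $y$ ranges over $\R$. Set
\[
\varphi=\log v,\qquad p=\varphi_y=v_x,\qquad e=\tfrac12(p^2+v^2).
\]
Then $E=\int e\,dy$ and $M=\int v^3dy$. Since $|v_y|\le e$,
\begin{equation}\label{sup}
v(y)\le\int_y^\infty e\,dy',\qquad v\le E/2,\qquad v^3\le2ve\le Ee .
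\end{equation}
Define
\begin{equation}\label{AB}
A(y)=\frac12\int_{-\infty}^y\exp\Big(-\int_{y'}^yv\Big)v^3(y')\,dy',\qquad
B(y)=\frac12\int_y^\infty\exp\Big(-\int_y^{y'}v\Big)v^3(y')\,dy'.
\end{equation}
These functions are positive, and
\begin{equation}\label{ABy}
A_y=\tfrac12v^3-vA,\qquad B_y=vB-\tfrac12v^3 .
\end{equation}
The velocity is $u=A+B\le M/2$, and its slope is $q:=u_x=B-A$. Along characteristics, Eq.~\eqref{bfam} becomes
\begin{equation}\label{ode}
\varphi_t=B-A,\qquad x_t=u .
\end{equation}

The map $\varphi\mapsto(A,B)$ is locally Lipschitz on $\varphi(\cdot,0)+C_b(\R)$ in the sup norm, so \eqref{ode} has a unique local solution. With $F=4AB=u^2-q^2$ and $J=uv-\frac13v^3$, Eqs.~\eqref{ABy} and \eqref{ode} give
\begin{equation}\label{laws}
v_t=u_y,\qquad p_t=q_y=J-\tfrac23v^3,\qquad (v^3)_t=\tfrac32F_y,\qquad e_t=J_y .
\end{equation}
The fluxes $F$ and $J$ vanish as $y\to\pm\infty$. Hence $M$ and $E$ are conserved, $|\varphi_t|\le M/2$, and the solution is global. The first identity in \eqref{laws} shows that $x_y=v$ for all time. The function defined by $m(x(y,t),t)=v^2(y,t)$, and by $m=0$ off the range of $x(\cdot,t)$, solves \eqref{bfam}. We refer to $\varphi$ as the solution.

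Translates in $y$ and $t$ of a solution are solutions, and so is the \emph{reflection} $\varphi(-y,-t)$. Unless stated otherwise, constants depend only on an upper bound for $E$ and on the cutoff functions involved. Note that $\int|J|\,dy\le\frac43M$, because $\int uv\,dy=\int u\,dx\le M$.

Let $\psi(y,t)$ be a smooth weight, bounded in $y$, with $\psi_y$ compactly supported in $y$. Then \eqref{laws} yields
\begin{equation}\label{weight}
\frac{d}{dt}\int(\psi e+\psi_yp)\,dy=\int\big(\psi_te+\psi_{yt}p-\tfrac23\psi_yv^3\big)\,dy .
\end{equation}
In particular, for a time-independent cutoff $\psi_R(y)=\psi((y-y_0)/R)$,
\begin{equation}\label{loc}
\Big|\int\psi_Re(y,t)\,dy-\int\psi_Re(y,0)\,dy\Big|\le C\big(|t|/R+R^{-1/2}\big).
\end{equation}

On the lefton $Q_c$ one has $u=cv$, hence $\varphi_t=c\varphi_y$. So although the lefton is stationary in $x$, it travels to the left in $y$ with speed $c$. It is this motion that separates leftons of different sizes.

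\subsection{Two a priori facts}

\begin{lemma}\label{drift}
For $T\ge1$ and all $y$, we have $\int_0^Tu(y,t)\,dt\le CT^{3/4}$.
\end{lemma}

\begin{proof}
We treat $A$; the argument for $B$ is symmetric. Let $\eta=T^{-1/4}$ and $R=KT/\eta$, with $K$ a large constant. Let $Z$ be the set of $y_0$ such that $v(y_0,t)\ge\eta$ for some $t\in[0,T]$.

At such a time the energy in $[y_0,y_0+1/\eta]$ is at least $\eta/8$. Indeed, either $v\ge\eta/2$ throughout this interval or $v$ varies by $\eta/2$ on it. By \eqref{loc}, the initial energy in $[y_0-2R,y_0+2R]$ is at least $\eta/16$. Hence $Z$ is covered by at most $C/\eta$ disjoint intervals of total length at most $CR/\eta\le CT^{3/2}$.

Put $D(y)=\int_0^TA\,dt$ and $D_+(y)=\int_0^T(A-\eta^2/2)_+\,dt$, so that $0\le D-D_+\le\eta^2T/2$. The function $D_+$ vanishes at $-\infty$, and by \eqref{ABy} it is nonincreasing outside the covering intervals. Since $A_y=\frac12(v-p)_t$, we have $\|D_y\|_{L^2}\le C$. On each covering interval $I$, the oscillation of $D_+$ is at most $\int_I|D_y|+\eta^2T/2$. Summing over $I$ gives $D_+\le C(T^{3/2})^{1/2}+C\eta T\le CT^{3/4}$.
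\end{proof}

It follows that
\begin{equation}\label{xb}
|x(y,t)-x(0,0)|\le C\big(|y|^{1/2}+t^{3/4}\big),\qquad t\ge1 .
\end{equation}

The next lemma is the usual concentration-compactness decomposition.

\begin{lemma}\label{prof}
Let $t_n\to\infty$. Along a subsequence there are finitely or countably many sequences $y_n^j$, with $|y_n^i-y_n^j|\to\infty$ for $i\ne j$, such that $\varphi(y_n^j+\cdot,t_n)$ converges locally uniformly to a finite-energy profile $\varphi^j$. The momenta $M^j$ of the profiles satisfy $\sum_jM^j=M$.
\end{lemma}

\begin{proof}
Suppose that $k\ge0$ sequences have been chosen, and let
\[
\eta_k=\lim_{R\to\infty}\limsup_{n\to\infty}\ \sup\{v(y,t_n):|y-y_n^j|\ge R\text{ for all }j\le k\}.
\]
If $\eta_k=0$, stop. Otherwise pass to a subsequence and choose $y_n^{k+1}$, diverging from the previous sequences, with $v(y_n^{k+1},t_n)\ge\eta_k/2$. Since $\varphi$ is uniformly H\"older continuous, a further subsequence has a profile there, of energy at least $\eta_k$. The energies of the profiles sum to at most $E$, so $\eta_k\to0$. By \eqref{sup}, the momentum not accounted for by the first $k$ profiles is at most $2E\eta_k$.
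\end{proof}

\section{The monotonicity formula}

\subsection{A pointwise inequality}

Fix $c>0$ and introduce the dimensionless variables
\begin{equation}\label{vars}
\theta=\frac{u}{cv},\quad r=\frac qu,\quad s=\frac pv,\quad n=\frac{2v^2}{3u},\quad
\rho=1-r^2,\quad \chi=\sqrt{\frac n\rho},\quad \sigma=s-r .
\end{equation}
Here $|r|<1$, since $A,B>0$. On $Q_c$ one has $\theta=\chi=1$ and $\sigma=0$. Let
\[
Y(s)=\begin{cases}s,&|s|\le\sqrt3,\\ 1/s,&|s|>\sqrt3,\end{cases}\qquad
h(\theta)=\begin{cases}\log\theta,&\theta\ge1,\\ -(1-\theta)-\frac12(1-\theta)^2,&\theta\le1.\end{cases}
\]
Put $\Gamma(s)=\int_0^sY(\tau)\,d\tau$, $\Lambda(s)=\int_0^s\tau Y(\tau)\,d\tau$ and $g=\theta h'(\theta)$. Define
\begin{align*}
G&=v\big(s\Gamma(s)-\Lambda(s)\big)+p(\varphi-1),\\
S_c&=cq\Big[h(\theta)+\varphi-1+\frac{r^2}6-\frac{\theta\rho\chi(\chi-1)}2-\frac{n-\rho}4\Big],
\end{align*}
and
\begin{equation}\label{D}
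\D_c=F-cJ-\tfrac23cv^3+c^2e+\tfrac13\big[(xe)_t-(xJ)_y\big]-cG_t+(S_c)_y .
\end{equation}
The first four terms are the flux of $\frac23v^3-ce$ across a line $y+ct=\mathrm{const}$. The remaining terms form a space-time divergence.

\begin{proposition}\label{point}
There is a continuous function $\Xi_*(r,\theta,n)\ge0$ on $(-1,1)\times(0,\infty)^2$, strictly positive when $\theta\ne1$, such that every solution satisfies
\[
\D_c\ge c\,uv\,\Xi_*(r,\theta,n)
\]
for all $t$ and almost all $y$.
\end{proposition}

\begin{proof}
In \eqref{D} we use $(xe)_t-(xJ)_y=ue-vJ$, $(p\varphi)_t=(q\varphi)_y$ and $J=p_t+\frac23v^3$, together with
\[
\big(v(s\Gamma-\Lambda)\big)_t=uv\big[(1-\tfrac32n)\Gamma-r\Lambda\big].
\]
This gives
\begin{equation}\label{D2}
\frac{\D_c}{cuv}=\theta\rho+\frac{1+s^2}{2\theta}-2n+\frac{\theta n}4(s^2-1+n)+r\Lambda-(1-\tfrac32n)\Gamma+\frac{(S_c/c-q\varphi)'}{u},
\end{equation}
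where the prime stands for $\partial_x=v^{-1}\partial_y$. We have
\[
u'=ur,\qquad r'=\rho-\tfrac32n,\qquad\theta'=-\theta\sigma,\qquad n'=n(r+2\sigma).
\]
Set
\[
\beta_1=\tfrac14\chi(\chi-1)(3\chi-1),\qquad \beta_0=\tfrac14\chi(\chi-1)(4\chi^2+\chi-2).
\]
The four parts of the last term in \eqref{D2} are
\begin{align*}
u^{-1}\big(q(h-1)\big)'&=(1-\tfrac32n)(h-1)-rg\sigma,\\
u^{-1}\big(\tfrac16qr^2\big)'&=\tfrac12(1-\tfrac32n)r^2-\tfrac13r^4,\\
-u^{-1}\big(\tfrac12q\theta\rho\chi(\chi-1)\big)'&=\theta\rho(r^2\beta_1+\rho\beta_0)-\tfrac14\theta n(n-\rho)-\tfrac12\theta rn\sigma,\\
-u^{-1}\big(\tfrac14q(n-\rho)\big)'&=\tfrac14(n-\rho)(1-2\rho+\tfrac32n)-\tfrac12rn\sigma .
\end{align*}
Adding, we obtain $\D_c=cuv\,\Xi$, where
\begin{equation}\label{Xi}
\begin{split}
\Xi={}&\theta\rho(1+r^2\beta_1+\rho\beta_0)+\frac{1+s^2}{2\theta}-1-\frac n2+\frac{\theta n\sigma^2}4-r\sigma\Big(g+\frac n2\Big)\\
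&+\tfrac14(n-\rho)(1-2\rho+\tfrac32n)+(\tfrac32n-1)\big(\Gamma(s)-\tfrac12r^2-h\big)+r\big(\Lambda(s)-\tfrac13r^3\big).
\end{split}
\end{equation}
By Lemma \ref{alg} in the Appendix, $\Xi\ge0$, with strict inequality if $\theta\ne1$. The function $\Xi$ is continuous, and it tends to infinity as $|s|\to\infty$, locally uniformly in the other variables. Hence $\Xi_*=\min_s\Xi$ has the required properties.
\end{proof}

The terms containing $\varphi$ were included in $G$ and $S_c$ so that, for $c$ in a compact subset of $(0,\infty)$,
\begin{equation}\label{GS}
|G|\le C(e^{1/4}+e),\qquad |S_c|+|\partial_cS_c|\le C(\sqrt u+\sqrt v).
\end{equation}
To check the first bound, note that $G=p\big(\log(|p|/\sqrt3)-\frac12\big)$ when $|s|\ge\sqrt3$, and that $|G|\le Cv(1+|\log v|)$ otherwise. For the second, $h+\varphi=\log(u/c)$ when $\theta\ge1$, while $u\le cv$ and $|h|\le\frac32$ when $\theta\le1$. Finally, $u\theta\rho\chi^2\le Cuv$, $u\theta\rho\chi\le Cu^{3/2}$ and $un=\frac23v^2$.

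\subsection{Integration over rays}

For $\zeta\in C_c^\infty(0,\infty)$ and $t\ne0$, define
\begin{equation}\label{I}
\I_\zeta(t)=\int_0^\infty\zeta(c)\int_{-\infty}^{-ct}\big(\tfrac23v^3-ce\big)(y,t)\,dy\,dc .
\end{equation}

\begin{proposition}\label{mono}
Let $\zeta\ge0$ and $1\le T_1\le T_2$. Then, with $c=-y/t$,
\begin{equation}\label{mor}
\I_\zeta(T_2)-\I_\zeta(T_1)=\int_{T_1}^{T_2}\!\!\int\zeta(c)\,\D_c\,dy\,\frac{dt}t+O\big(T_1^{-1/8}\big).
\end{equation}
Consequently,
\begin{equation}\label{two}
\I_\zeta(T_1)-\I_\zeta(-T_1)\le\I_\zeta(T_2)-\I_\zeta(-T_2)+C_\zeta T_1^{-1/8}.
\end{equation}
The constants depend only on $\zeta$ and on an upper bound for $E$.
\end{proposition}

\begin{proof}
By \eqref{laws},
\[
\I_\zeta'(t)=\frac1t\int\zeta(c)\big(F-cJ-\tfrac23cv^3+c^2e\big)\,dy,\qquad c=-y/t .
\]
Normalize $x(0,0)=0$, substitute \eqref{D}, and integrate the divergence terms by parts over a time interval contained in $[T,2T]$. The weights $\zeta(c)/t$ and $c\zeta(c)/t$ are $O(T^{-1})$, their derivatives are $O(T^{-2})$, and they are supported in $|y|\le CT$. The dependence of $S_c$ on $c=-y/t$ adds a term of size $T^{-2}|\partial_cS_c|$. By \eqref{GS}, the error is at most
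\[
\frac CT\sup_t\int_{|y|\le CT}\big(|x|e+e+e^{1/4}\big)dy
+\frac C{T^2}\int_T^{2T}\!\!\int_{|y|\le CT}\big(|x|(e+|J|)+e+e^{1/4}+\sqrt u\big)dy\,dt .
\]
Here $|x|\le CT^{3/4}$ by \eqref{xb}, and $\int e^{1/4}dy\le CT^{3/4}$ by H\"older's inequality. Also $\int_T^{2T}\sqrt u\,dt\le CT^{7/8}$ by Lemma \ref{drift}. So the error is $O(T^{-1/8})$, and dyadic summation gives \eqref{mor}.

For the reflected solution, the functional \eqref{I} equals a constant minus $\I_\zeta(-t)$. Applying \eqref{mor} and $\D_c\ge0$ to both solutions gives \eqref{two}.
\end{proof}

Since $\I_\zeta$ is bounded, it converges as $t\to\pm\infty$. By linearity this holds for $\zeta$ of either sign. Moreover,
\begin{equation}\label{fin}
\int_1^\infty\!\!\int\zeta(c)\,\D_c\,dy\,\frac{dt}t<\infty\qquad\text{for }\zeta\ge0 .
\end{equation}

\section{Proof of the main results}

\subsection{The asymptotic speeds}

For $t>0$, let $\mu_t$ and $\nu_t$ be the images of $v^3dy$ and $e\,dy$ under the map $y\mapsto c=-y/t$. By \eqref{loc} with $R=Kt$, and by \eqref{sup},
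\begin{equation}\label{tight}
\limsup_{t\to\infty}\,(\mu_t+\nu_t)\{|c|\ge2K\}\le C/K .
\end{equation}

\begin{proposition}\label{speeds}
There is a finite or infinite sequence $c_1^+\ge c_2^+\ge\dots>0$ satisfying \eqref{sums} such that, as $t\to+\infty$,
\[
\mu_t\to\mu=\sum_j6(c_j^+)^2\delta_{c_j^+}\ \text{ narrowly on }\R,\qquad
\nu_t\to\nu=\sum_j4c_j^+\delta_{c_j^+}\ \text{ vaguely on }(0,\infty).
\]
Along some sequence $t_n\to\infty$, the profiles of Lemma \ref{prof} are exactly the leftons $Q_{c_j^+}$.
\end{proposition}

\begin{proof}
\emph{Convergence on $(0,\infty)$.} Let $f\in C_c^\infty(0,\infty)$ and take $\psi=tf(-y/t)$ in \eqref{weight}. The left side is the derivative of $t\int f\,d\nu_t+O(t^{1/2})$. The right side is
\[
\int(f-cf')\,d\nu_t+\tfrac23\int f'\,d\mu_t+O(t^{-1/2})=\I_{f''}(t)+O(t^{-1/2}).
\]
Hence $\int f\,d\nu_t$ converges to $\lim\I_{f''}$. This defines a finite vague limit $\nu$, and it shows that $\int f'\,(\frac23d\mu_t-c\,d\nu_t)\to0$.

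So every vague limit point $\mu$ of $\mu_t$ on $(0,\infty)$ satisfies $\frac23\mu-c\nu=k\,dc$ for some constant $k$. If $k>0$ then $\mu$ would be infinite, and if $k<0$ then $\nu$ would be infinite. Therefore $\mu_t\to\mu=\frac32c\nu$ on $(0,\infty)$.

\emph{No momentum is lost.} Let $0\le f\le1$ be smooth, equal to $1$ on $[-K,\delta]$, and compactly supported in $(-\infty,2\delta)$. In \eqref{weight}, take for $\psi$ a primitive of $f$ evaluated at $-y/t$. We find that
\[
t^{-1}\Big(\tfrac23\int f\,d\mu_t-\int cf\,d\nu_t\Big)+O(t^{-3/2})
\]
is the derivative of a bounded function. Thus $\liminf_{t\to\infty}\mu_t[-K,\delta]\le3\delta E$. Letting $\delta\to0$ and $K\to\infty$ and using \eqref{tight}, we get $\mu(0,\infty)=M$. So the convergence of $\mu_t$ is narrow.

It follows that for any sequence $t_n\to\infty$, after passing to a subsequence, the profiles of Lemma \ref{prof} satisfy
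\begin{equation}\label{atoms}
-y_n^j/t_n\to c^j\in(0,\infty),\qquad \mu=\sum_jM^j\delta_{c^j}.
\end{equation}

\emph{Identification of the profiles.} By \eqref{fin} and a diagonal argument, we can choose $t_n$ so that $\int\zeta(c)\D_c\,dy\to0$ at $t=t_n$ for every $\zeta\ge0$ in $C_c^\infty(0,\infty)$. Fix a profile and write $c=c^j$. The translates of $A$ and $B$ are uniformly Lipschitz. Along a subsequence they converge locally uniformly to positive functions satisfying \eqref{ABy}.

Proposition \ref{point} now gives $\theta\equiv1$ in the limit, that is, $u=cv$. Hence $q=cp$ and $p_y=v^2-v^3/c$. The function $p^2-v^2+2v^3/(3c)$ is then constant and integrable, so it is zero. This is the homoclinic orbit $v=\frac32c\sech^2((x-x_0)/2)$. So the profile is $Q_c$ and $M^j=6c^2$. The proposition follows from \eqref{atoms}, $\mu=\frac32c\nu$ and $\nu(0,\infty)\le E$.
\end{proof}

We take Proposition \ref{speeds} as the definition of $c_j^+$, $N^+$ and $R^+$, and define $c_j^-$, $N^-$ and $R^-$ by reflection. Put $\Phi^\pm(c)=\sum_j4c_j^\pm(c_j^\pm-c)_+$. Then
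\[
\I_\zeta(+\infty)=\int\zeta\,\Phi^+dc,\qquad \I_\zeta(-\infty)=\int\zeta\,\big(\tfrac23M-cE-\Phi^-\big)dc .
\]
Using \eqref{sums} in both time directions, we obtain
\begin{equation}\label{Theta}
\I_\zeta(+\infty)-\I_\zeta(-\infty)=\int\zeta\,\Theta\,dc,\qquad
\Theta(c)=\sum_\pm\Big(\tfrac12cR^\pm+2\sum_jc_j^\pm|c_j^\pm-c|\Big).
\end{equation}

\subsection{Solutions without radiation}

\begin{proof}[Proof of Theorem \ref{inel}]
Choose $c_0>0$ with $2c_0<\min_jc_j^+$. Since $R^+=0$, the energy in $\{y\ge-2c_0t\}$ tends to zero as $t\to+\infty$. By \eqref{sup}, so does the supremum of $v$ on this set.

Let $f$ be smooth and nonincreasing, with $f=1$ on $(-\infty,c_0]$ and $f=0$ on $[2c_0,\infty)$. Since $f$ and $-f'$ are nonnegative with bounded second derivatives, $f'^2\le Cf$ and $f''^2\le C|f'|$. Take $\psi=f(-y/t)$ in \eqref{weight}. For large $t$,
\[
\frac d{dt}\int(\psi e+\psi_yp)\,dy\ge\frac1t\int|f'|\big(c_0e-\tfrac23v^3\big)dy-\frac C{t^2}\int|f'|^{1/2}|p|\,dy\ge-\frac C{t^2}.
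\]
The integral on the left tends to zero, so it is at most $C/t$. Also $\int|\psi_yp|\,dy\le\frac12\int\psi e\,dy+C/t$. Hence $\int\psi e\,dy\le C/t$. By \eqref{sup} and \eqref{AB}, $v\le C/t$ and $B\le C/t^2$ on $\{y\ge-c_0t\}$.

Now $(x+\varphi)_t=2B>0$, so for each $y$ the quantity $x+\varphi$ increases to a finite limit as $t\to+\infty$. The limit is independent of $y$, because $(x+\varphi)_y=v+p\to0$ in $L^2_{\rm loc}$. Thus $x+\varphi$ is bounded above on $\R^2$. The same argument for the reflected solution bounds $\varphi-x$ above. Therefore, with a constant depending on the solution,
\[
v\le Ce^{-|x|}\qquad\text{for all }t .
\]

Consider the sequence $t_n$ of Proposition \ref{speeds}. By the last bound, the positions $x(y_n^j,t_n)$ are bounded. On the other hand, a lefton profile has $\int v\,dy=\infty$ on each half-line, so distinct profiles separate in $x$. Hence $N^+=1$, and $M=\frac38E^2$ by \eqref{sums}.

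The sharp inequality of Sz.-Nagy \cite{nagy} states that $\int w^4\le3^{-1/2}\|w\|_{L^2}^3\|w_x\|_{L^2}$ for $w\in H^1(\R)$, with equality only for $w=a\sech(k(x-x_0))$. It implies $M\le\frac38E^2$, with equality only if in addition $k=\frac12$. So $m_0$ is a lefton.
\end{proof}

In particular, by \eqref{Theta},
\begin{equation}\label{rig}
\Theta(c)=0\text{ for some }c>0\quad\Longrightarrow\quad m_0\text{ is a translate of }Q_c .
\end{equation}

\subsection{Convergence for all times}

\begin{proposition}\label{limit}
Suppose that $t_n\to\infty$, that $-y_n/t_n\to c_*>0$, and that $\varphi(y_n+\cdot,t_n)$ converges locally uniformly. Then the limit is the lefton $Q_{c_*}$.
\end{proposition}

\begin{proof}
Let $\I_\zeta^n$ be the functional \eqref{I} of the translated solution $\varphi(y_n+y,t_n+t)$. Take $0<\eta<c_*$ and $\zeta\ge0$ supported in $(c_*-\eta,c_*+\eta)$, with $\int\zeta=1$.

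The inner integral in $\I_\zeta^n(\pm t_n/2)$ equals $(\frac23\mu_t-c\nu_t)(c',\infty)$, where $t=(1\pm\frac12)t_n$ and $|c'-c_*|\le\eta+o(1)$. By Proposition \ref{speeds} and \eqref{tight}, both numbers $\I_\zeta^n(\pm t_n/2)$ are asymptotically within $2\eta E$ of $\Phi^+(c_*)$. So \eqref{two} gives, for every $T\ge1$,
\begin{equation}\label{small}
\limsup_{n\to\infty}\big[\I_\zeta^n(T)-\I_\zeta^n(-T)\big]\le C_\zeta T^{-1/8}+4\eta E .
\end{equation}
By \eqref{laws}, the difference in brackets is the value at $y_0=0$ of the local expression
\begin{equation}\label{local}
\begin{split}
\int\zeta(c)\Big\{\int_{-T}^T(F-cJ)(y_0,t)\,dt&+\int_{y_0-cT}^{y_0}\big(ce-\tfrac23v^3\big)(y,T)\,dy\\
&+\int_{y_0}^{y_0+cT}\big(ce-\tfrac23v^3\big)(y,-T)\,dy\Big\}dc ,
\end{split}
\end{equation}
evaluated on the translated solution. Replacing $y_n$ by $y_n+y_0$ shows that \eqref{local} obeys the bound \eqref{small} for every fixed $y_0$.

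The translates of $\varphi$, $A$ and $B$ are equicontinuous in $(y,t)$. Along a subsequence they converge locally uniformly on $\R^2$, and we denote the limits by the same letters. The limits satisfy $\varphi_t=B-A$ and \eqref{ABy}. They have energy at most $E$ at each time, and $A,B$ are positive and bounded. The energy density enters \eqref{local} with a positive sign. So, by weak lower semicontinuity, the value of \eqref{local} on the limit is also at most $C_\zeta T^{-1/8}+4\eta E$.

We next check that the limit is a solution, which requires \eqref{AB}. The limits $F(\pm\infty,t)\ge0$ exist, because $F_y=2v^3q$ is integrable. Let $y_0\to\pm\infty$ in \eqref{local} and discard the nonnegative terms $ce$. The terms with $J$ and $v^3$ tend to zero, and we get
\[
\int_{-T}^TF(\pm\infty,t)\,dt\le C_\zeta T^{-1/8}+4\eta E .
\]
Letting $T\to\infty$ and then $\eta\to0$ gives $F(\pm\infty,t)=0$ for almost every $t$.

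Let $x$ be a primitive of $v$ in $y$, and write $F=4(Ae^x)(Be^{-x})$. By \eqref{ABy}, the first factor increases and the second decreases. Hence $Be^{-x}\to0$ at $+\infty$ and $Ae^x\to0$ at $-\infty$. Integrating \eqref{ABy} gives \eqref{AB} for almost every $t$, and then for every $t$ by continuity. So the limit is a solution.

For this solution, \eqref{local} equals $\I_\zeta(T)-\I_\zeta(-T)$ at $y_0=0$. Letting $T\to\infty$ and using \eqref{Theta}, we find that its function $\Theta$ satisfies $\int\zeta\Theta\,dc\le4\eta E$. Letting $\eta\to0$ gives $\Theta(c_*)=0$, and \eqref{rig} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $t_n\to\infty$ be arbitrary and apply Lemma \ref{prof}. By \eqref{atoms} and Proposition \ref{limit}, the profile $\varphi^j$ is the lefton $Q_{c^j}$, and $\mu=\sum_j6(c^j)^2\delta_{c^j}$. So the numbers $c^j$ are the numbers $c_j^+$, with the same multiplicities. After passing to a subsequence and relabeling, we may assume that $c^j=c_j^+$ and $y_n^{j+1}-y_n^j\to+\infty$.

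A lefton profile covers the whole $x$-axis. Hence there are points $x_n^j$, with $x_n^{j+1}-x_n^j\to+\infty$, such that $m(x_n^j+\cdot,t_n)\to Q_{c_j^+}$ locally uniformly. Since $m\ge0$ and $\int m=\sum_j6(c_j^+)^2$, we obtain for each finite $k\le N^+$
\[
\limsup_{n\to\infty}\Big\|m(\cdot,t_n)-\sum_{j\le k}Q_{c_j^+}(\cdot-x_n^j)\Big\|_{L^1}\le\sum_{j>k}6(c_j^+)^2 .
\]
Every sequence of times has such a subsequence. Therefore, for given $k$, $L$ and $\varepsilon>0$, at all large times there are $k$ ordered points, at least $L$ apart, for which this norm is at most $\varepsilon+\sum_{j>k}6(c_j^+)^2$. A diagonal choice of $k$, $L$ and $\varepsilon$ produces functions $x_j(t)$ with $x_{j+1}-x_j\to+\infty$ for which \eqref{res} holds in $L^1$.

Both $m$ and the sum of leftons are uniformly H\"older continuous, so \eqref{res} also holds in $L^\infty$. Finally, $m(x_j(t),t)\ge(c_j^+)^2$ for large $t$. By the narrow convergence of $\mu_t$, the label of the point $x_j(t)$ then satisfies $|y|\le2c_1^+t$, and \eqref{xb} gives $x_j(t)=O(t^{3/4})$.
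\end{proof}

\section{Conclusions and Future Directions}

At $b=-2$, the formation of leftons seen in simulations holds for all positive momenta of finite energy. The leftons carry all the momentum, their amplitudes converge, and they cannot interact elastically.

The proof does not cover the rest of the range $b<-1$. The conservation laws \eqref{laws} have analogues for every such $b$. The essential use of $b=-2$ is in Proposition \ref{point}, where the corrector $G$ is elementary and the inequality can be checked by hand. An inequality of the same type for other values of $b$ is the natural next goal. We also leave open whether localized data produce only finitely many leftons, and what the true rate of separation of the centers is. The exponent $3/4$ is unlikely to be sharp.

\appendix
\section{Positivity of $\Xi$}

\begin{lemma}\label{alg}
Let $|r|<1$, $\theta>0$, $n>0$ and $s\in\R$, with $\rho$, $\chi$ and $\sigma$ as in \eqref{vars}. The function \eqref{Xi} is nonnegative, and it is positive if $\theta\ne1$.
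\end{lemma}

Since $\Xi$ is invariant under $(r,s)\mapsto(-r,-s)$, we assume $r\ge0$. We use the following notation.
\begin{itemize}
\item For $\theta\ge1$: $z=\theta-1$, $\lambda=\log\theta$ and $\varepsilon=z/\theta$. Here $g=1$.
\item For $\theta\le1$: $a=1-\theta$. Here $g=1-a^2$.
\item $\xi=\chi^2-1$. Also $d=\chi-1$ if $\chi\ge1$, and $\omega=-\xi$ if $\chi\le1$.
\end{itemize}
Elementary algebra gives
\begin{align}
\beta_1&=\tfrac14\xi+d^2+\tfrac34d^3,&\beta_0&=\tfrac38\xi+\tfrac{21}8d^2+\tfrac{13}4d^3+d^4&&(\chi\ge1),\label{b1}\\
\beta_1&\ge-\tfrac14\omega(1-\omega),&\beta_0&\ge-\tfrac38\omega(1-\omega)&&(\chi\le1).\label{b2}
\end{align}
The two inequalities reduce to $3\chi-1\le\chi+\chi^2$ and $5\chi^2-\chi-4\le0$.

\subsection{The range $0\le s\le\sqrt3$}

Here $\Gamma=s^2/2$ and $\Lambda=s^3/3$. Expanding \eqref{Xi} in $\sigma$ gives
\begin{equation}\label{exp}
\Xi=H+\rho(r^2\Pi_1+\rho\Pi_0)+r(T+\rho\xi)\sigma+\big(r^2K_1+\rho K_0+\tfrac13rs\big)\sigma^2,
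\end{equation}
where
\begin{gather*}
H=\frac1\theta-1+h,\qquad T=\frac1\theta-g,\qquad P=\theta-\frac1{2\theta}-\frac12-\frac32h,\\
\Pi_1=P-\xi\big(\tfrac14+\tfrac32h\big)+\theta\beta_1,\qquad
\Pi_0=P-\xi\big(\tfrac38+\tfrac32h\big)+\tfrac38\xi^2+\theta\beta_0,\\
K_1=\frac1{2\theta}+\frac16,\qquad K_0=\frac1{2\theta}-\frac12+\frac{\chi^2(\theta+3)}4 .
\end{gather*}
We discard the nonnegative term $rs\sigma^2/3$ and set $\kappa=1/(4K_1)=3\theta/(2(3+\theta))$. First we show that
\begin{equation}\label{base}
H-\kappa T^2\ge0,\quad\text{with equality only at }\theta=1 .
\end{equation}

For $\theta\ge1$ we have $T=-\varepsilon$ and
\[
H-\kappa T^2=\sum_{j\ge2}\Big(\frac1j-\frac38\Big(\frac34\Big)^{j-2}\Big)\varepsilon^j,
\]
in which all coefficients are positive. The Taylor series in $\lambda$ also gives $P\ge\frac14(\lambda^2+\lambda^3)$.

For $\theta\le1$,
\[
H=\frac{a^2(1+a)}{2\theta},\qquad T=\frac{a(1+a\theta)}\theta,\qquad P=\frac34a^2-\frac{a^2}{2\theta},
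\]
and
\[
4K_1H-T^2=\frac{a^2}{3\theta^2}\big[(1-2a)^2+a(1-a)^2+5a^3-3a^4\big].
\]
This proves \eqref{base}.

\medskip\noindent{\bf Case 1: $\chi\ge1$.}
Then $K_0\ge K_1$, and minimizing \eqref{exp} over $\sigma$ gives
\[
\Xi\ge(H-\kappa T^2)+\rho\big[r^2(\Pi_1+\kappa T^2-2\kappa T\xi)+\rho(\Pi_0+\kappa T^2-\kappa\xi^2)\big].
\]
We show that both inner brackets are nonnegative, using \eqref{b1} and $\xi=2d+d^2$.

Let $\theta\ge1$. Then $-2\kappa T=3z/(4+z)$, and differentiation shows that $z/4+3z/(4+z)\ge\lambda$. Hence
\[
\Pi_1-2\kappa T\xi\ge P-\tfrac12\lambda\xi+\theta d^2\ge\tfrac14\lambda^2-\lambda d+d^2\ge0 .
\]
Next, $0\le\kappa-\frac38\le\frac9{32}z$ and $\varepsilon^2\ge\lambda^2-\lambda^3$, so that $P+\kappa T^2\ge\frac12\lambda^2$. Using $z\ge\lambda$,
\begin{align*}
\Pi_0+\kappa T^2-\kappa\xi^2&\ge\tfrac12\lambda^2-\tfrac98\lambda\xi+\theta\big(\tfrac{21}8d^2+\tfrac{13}4d^3+d^4\big)-\tfrac9{32}z\xi^2\\
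&\ge\tfrac12\lambda^2-\tfrac94\lambda d+\tfrac{21}8d^2\ge0 .
\end{align*}

Let $\theta\le1$. Then
\[
\kappa\le\tfrac38,\qquad P+\kappa T^2\ge a^2\Big(\frac34-\frac1{2(3+\theta)}\Big)\ge0,\qquad 2\kappa T\le a+\tfrac34a^2 .
\]
The two brackets are therefore at least $a\xi/4$ and $9a\xi/8$, respectively.

\medskip
For the two remaining cases, in which $\chi\le1$, Eq.~\eqref{b2} gives
\begin{equation}\label{Pi}
\Pi_1\ge P+\omega\Big(\frac{3h}2-\frac{\theta-1}4\Big)+\frac\theta4\omega^2,\qquad
\Pi_0\ge P+\omega\Big(\frac{3h}2-\frac{3(\theta-1)}8\Big)+\frac{3(1+\theta)}8\omega^2 .
\end{equation}

\noindent{\bf Case 2: $\chi\le1$ and $\theta\ge1$.}
Here $K_0\ge\varepsilon(\frac12-\omega)\ge-\frac12\varepsilon\omega^2$. Also $\sigma^2\le r^2+3\rho$, because $0\le s\le\sqrt3$. Minimizing $r(T+\rho\xi)\sigma+r^2K_1\sigma^2$ over $\sigma$, we get
\[
\Xi\ge(H-\kappa\varepsilon^2)+\rho\big[r^2\big(\Pi_1-2\kappa\varepsilon\omega-\tfrac12\varepsilon\omega^2\big)+\rho\big(\Pi_0-2\kappa\varepsilon\omega-\kappa\omega^2-\tfrac32\varepsilon\omega^2\big)\big].
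\]
By \eqref{Pi}, each inner bracket is at least a polynomial $P+k_1\omega+k_2\omega^2$. Such a polynomial is nonnegative on $[0,1]$ if $P$, $P+k_1$ and $P+k_1+k_2$ are nonnegative. We use $P+\frac32\lambda=z+\frac12\varepsilon$ and $2\kappa\varepsilon=3z/(4+z)$.

For the first bracket, $P+k_1\ge\frac12\varepsilon$ and $k_2\ge-\frac12\varepsilon$. For the second,
\[
P+k_1=\frac{z(12+5z+5z^2)}{8(1+z)(4+z)},\qquad
P+k_1+k_2=\frac{12-18z+2z^2+8z^3}{8(1+z)(4+z)} .
\]
The last numerator is positive, since $8z^3+6+6\ge3\cdot288^{1/3}z\ge19z$.

\medskip\noindent{\bf Case 3: $\chi\le1$ and $\theta<1$.}
Here $r^2K_1+\rho K_0\ge K:=r^2K_1+\rho a/(2\theta)>0$. By \eqref{Pi}, $2H+\Pi_1\ge V$ and $H+\Pi_0\ge W$, where
\[
V=\frac{a^2(5+a)}{4\theta}-\frac{a(5+3a)}4\omega+\frac\theta4\omega^2,\qquad
W=\frac{a^2(3-a)}{4\theta}-\frac{3a(3+2a)}8\omega+\frac{3(2-a)}8\omega^2 .
\]
Minimizing over $\sigma$ and using $r^2+\rho=1$, we obtain
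\begin{align*}
4\theta K\,\Xi&\ge\big(\tfrac23(4-a)r^2+2a\rho\big)\big(r^4H+r^2\rho V+\rho^2W\big)-\theta r^2\big(r^2T+\rho(T-\omega)\big)^2\\
&=k_0r^6+k_1r^4\rho+k_2r^2\rho^2+2aW\rho^3 .
\end{align*}
The coefficient $k_0=\theta(4K_1H-T^2)$ is positive by \eqref{base}. The next two are given by
\begin{align*}
6k_1&=(4-a)\theta\omega^2-a(8-5a+9a^2)\omega+\frac{a^2}\theta\big(8-19a+17a^2+24a^3-12a^4\big),\\
k_2&=\frac{4-a^2}4\omega^2-a\Big(1+\frac74a+3a^2\Big)\omega+\frac{a^2}\theta\Big(1-\frac23a+\frac53a^2+2a^3-a^4\Big).
\end{align*}
Each of $6k_1$, $k_2$ and $W$ is a quadratic in $\omega$ with positive leading coefficient. The negatives of their discriminants are, respectively,
\begin{gather*}
a^2\big[(8-16a-5a^2+10a^3)^2+3a^2+86a^3-74a^4+148a^5-100a^6\big],\\
\frac{a^2}\theta\Big[3-\frac{31}6a+\frac5{48}a^2+\frac{347}{48}a^3-\frac{25}6a^4+7a^5+a^6\Big],\\
\frac{3a^2}{64\theta}\big[21-49a+32a^2+12a^3\big].
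\end{gather*}
All three are positive for $0<a<1$. This is clear for the first. The second bracket is at least $3-\frac{31}6a+3a^3$, and $3a^3+\frac32+\frac32\ge3(27/4)^{1/3}a>\frac{31}6a$. For the third, $49^2<4\cdot21\cdot32$. Hence $\Xi>0$.

\subsection{Negative values of $s$}

Write $\Xi(s)$ for the dependence on $s$, and let $s\ge0$. Note that $0\le\Lambda(s)\le\min(s,s^2/\sqrt3)$ and $\Gamma(s)\le s^2/2$. If $\theta\ge1$, then
\[
\Xi(-s)-\Xi(s)=2r\big[s+\tfrac12n(\theta+1)s-\Lambda(s)\big]\ge0 .
\]
If $\theta\le1$, we discard the nonnegative terms proportional to $n$ and use $a\theta\le\frac14$:
\[
\Xi(-s)-\Xi(0)\ge\frac{s^2}{2\theta}-\Gamma(s)+r\big(gs-\Lambda(s)\big)\ge s^2\Big(\frac a{2\theta}-\frac{a^2}{\sqrt3}\Big)\ge0 .
\]
So it is enough to consider $s\ge0$.

\subsection{The range $s\ge\sqrt3$}

Here $\Lambda=s$ and $\Gamma=\frac32+\log(s/\sqrt3)$. Since $g\le1$,
\[
\partial_s\Xi\ge\frac s\theta+\frac{\theta n(s-1)}2+\frac{3n/2-1}s-\frac n2 .
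\]
The right side is nonnegative for all $s\ge\sqrt3$ in each of the following situations.
\begin{itemize}
\item $n\le\frac23$ and $\theta\le3$. Then $s/3+(3n/2-1)/s-n/2$ is affine in $n$, and nonnegative at $n=0$ and $n=\frac23$.
\item $n\ge\frac23$ and $\theta\ge\frac32$. Then $\theta(s-1)\ge1$.
\item $\frac23\le n\le10$. Then the first two terms sum to at least $\sqrt{2ns(s-1)}\ge n/2$.
\end{itemize}
In these situations $\Xi(s)\ge\Xi(\sqrt3)$, which has already been estimated. Two regions remain.

\medskip\noindent{\bf Case 4: $n\ge10$ and $\theta\le\frac32$.}
Here $\beta_0,\beta_1\ge0$ and $\Gamma-\frac12r^2-h\ge\frac12$. Moreover,
\[
-rg\sigma+r(s-\tfrac13r^3)\ge0,\qquad \frac{s^2}{2\theta}-\frac{rn\sigma}2\ge\frac{s^2}3-\frac{ns}2\ge-\frac{3n^2}{16}.
\]
Therefore
\[
\Xi\ge-1-\frac n2-\frac{3n^2}{16}+\Big(\frac{3n}2-1\Big)\Big(\frac{n-1}4+\frac12\Big)=\frac{3n^2}{16}-\frac{3n}8-\frac54>0 .
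\]

\noindent{\bf Case 5: $n\le\frac23$ and $\theta\ge3$.}
Here $\theta\sigma\ge2$, so $\theta n\sigma^2/4\ge rn\sigma/2$. Let $k=1-\frac32n\in[0,1]$. From $\tau^2/2-\log\tau\ge\frac12$, applied with $\tau=s/\sqrt\theta$, we get
\[
\frac{1+s^2}{2\theta}+k(\lambda-\Gamma)\ge k\Big(\frac1{2\theta}+\frac{\lambda+\log3}2-1\Big)\ge k\Big(\log3-\frac56\Big)\ge\frac k4 .
\]
Substituting in \eqref{Xi},
\[
\Xi\ge\theta\rho(1+r^2\beta_1+\rho\beta_0)+\frac5{12}-\frac{11}8n-\frac{13}{12}\rho+\Big(\frac{\rho^2}6-\frac{n\rho}8+\frac{3n^2}8\Big).
\]
The last bracket is nonnegative. Since $n=\rho(1+\xi)$ and $\theta\ge3$, it suffices to check that
\[
3(1+r^2\beta_1+\rho\beta_0)\ge\tfrac{59}{24}+\tfrac{11}8\xi .
\]
For $\chi\le1$ this follows from \eqref{b2}, as the left side is at least $3-\frac98\omega$. For $\chi\ge1$, Eq.~\eqref{b1} shows that the difference of the two sides is at least $\frac{13}{24}-\frac54d+\frac{19}8d^2>0$. Thus $\Xi\ge\frac5{12}$, and Lemma \ref{alg} is proven.\qed

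\end{document}
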